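\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lmax}{\lambda_{\max}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Tracy--Widom scale concentration and local laws for Gaussian matrices with arbitrary covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Matrix concentration inequalities apply to Gaussian matrices with any covariance, but their error terms are far larger than the true fluctuations at the spectral edge. Brailovskaya and van Handel reached the Tracy--Widom scale for independent entries. We reach it for arbitrarily dependent Gaussian entries. If $X$ is a centered Hermitian Gaussian matrix of dimension $d$, with $\sigma^2=\|\E X^2\|$ and $v^2=\|\operatorname{Cov}(X)\|$, then with high probability
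\[
\|X\|\le 2\sigma+Cv^{4/3}\sigma^{-1/3}(\log d)^{2/3}.
\]
All three exponents are optimal. Versions hold for rectangular matrices and for nonzero means.

When $\E X^2=I$, the number $N=v^{-2}$ acts as an effective dimension. We prove a two-sided edge bound, the semicircle law down to scale $\log d/N$ in the bulk, rigidity of all eigenvalues, and the optimal delocalization bound $\|u\|_\infty^2\lesssim\log d/N$ for all eigenvectors. Neither flatness nor decay of correlations is assumed. The proofs compare the resolvent with the solution of the Dyson equation, after placing the random self-energy inside the resolvent.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Random matrices in statistics, computer science and functional analysis are often inhomogeneous, and their entries are often dependent. Two bodies of theory describe their spectra. Local laws locate each eigenvalue to within its natural fluctuation, under strong structural hypotheses. Matrix concentration inequalities need almost no structure, and give much coarser information. This paper asks how much of the precision of the first theory survives in the generality of the second.

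Our model is an arbitrary Hermitian matrix with jointly Gaussian entries,
\begin{equation}\label{eq:model}
X=A_0+W,\qquad W=\sum_{i=1}^n g_iA_i .
\end{equation}
Here $A_0,\dots,A_n$ are deterministic Hermitian $d\times d$ matrices and the $g_i$ are independent standard real Gaussians. Define
\begin{equation}\label{eq:param}
S(B):=\sum_{i=1}^nA_iBA_i,\qquad \sigma^2:=\|S(I)\|,\qquad
v:=\sup_{\alpha\in\C^n,\ \|\alpha\|\le1}\Big\|\sum_{i=1}^n\alpha_iA_i\Big\|_F .
\end{equation}
Thus $v^2$ is the operator norm of the covariance matrix of the entries. We assume $v>0$. Every result remains true if $v$ is replaced by a larger number.

Suppose for the moment that $A_0=0$ and $S(I)=I$, and put $N=v^{-2}$. The intrinsic freeness theorems \cite{BBvH,BCSvH} place $\|X\|$ within $CN^{-1/4}(\log d)^{3/4}$ of $2$. For the GUE, where $N=d$, the true deviation is $N^{-2/3}$. This is smaller even than the scale $N^{-1/2}$ given by Gaussian concentration, a phenomenon called superconcentration. Brailovskaya and van Handel \cite{BvH} proved upper tail bounds at the scale $N^{-2/3}$ for every variance profile with \emph{independent} entries. Their moment comparison relies on independence. To our knowledge, it has remained open whether such matrix superconcentration inequalities hold for a general covariance. We show that they do.

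Our approach resembles the analysis of heterogeneous noise by Liu, Wang and Wang \cite{LWW}. They compare the resolvent $G$ with the solution $\Phi$ of the quadratic vector equation, which carries the deterministic second-order effect of the noise. They split the difference using the \emph{random} self-energy $S(G)$, and bound each part using only upper bounds on the variances. Their argument treats independent entries and spectral parameters $|z|\ge6\sigma$. We put the random self-energy into the definition of the resolvent, which then becomes an exact martingale. This carries the comparison to the edge and into the bulk, and it does not use independence of the entries.

\bigskip
\noindent\textbf{Roadmap.}
The main theorems are stated next. Section~\ref{sec:app} gives examples, Section~\ref{sec:sharp} discusses the exponents, and Section~\ref{sec:related} reviews earlier work. Section~\ref{sec:prelim} contains two preliminary bounds, and Section~\ref{sec:inputs} states the two technical inputs. The theorems are deduced from them in Sections~\ref{sec:edge} and~\ref{sec:local}. The inputs are proved in the appendices.

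\bigskip
\noindent\textbf{Notation.}
The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$, and $\tr=d^{-1}\Tr$. We write $\Re B=(B+B^*)/2$ and $\Im B=(B-B^*)/2i$. The symbol $\preceq$ is the positive semidefinite order, and a scalar in a matrix expression means that multiple of $I$. The letters $c,C$ denote positive absolute constants, and $C_D$ depends only on $D$.

\subsection{The upper edge}

Lehner's formula \cite{Leh} (see also \cite{BCSvH}) identifies the upper edge of the free model of $X$ as
\[
\lambda_{\rm free}=\inf_{M\succ0}\lmax\big(A_0+M^{-1}+S(M)\big).
\]
Our first theorem bounds $\lmax(X)$ by the same expression, with an error determined by the test matrix $M$.

\begin{theorem}[Upper edge at the Tracy--Widom scale]\label{thm:edge}
Let $M\succ0$ and $I\preceq Q\preceq\kappa I$ satisfy
\begin{equation}\label{eq:stable}
S(MQM)\preceq Q .
\end{equation}
For every $p\ge\log(2d)$, with probability at least $1-e^{-p}$,
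\[
\lmax(X)\le\lmax\big(A_0+M^{-1}+S(M)\big)+C\kappa^{4/3}\,v^{4/3}\|M\|^{1/3}p^{2/3}.
\]
\end{theorem}

For centered matrices, a natural choice of $M$ satisfies \eqref{eq:stable} with $Q=I$, so no hypothesis remains.

\begin{coro}[Matrix superconcentration]\label{cor:super}
\textup{(i)} For $p\ge\log(2d)$, with probability at least $1-2e^{-p}$,
\[
\|W\|\le2\sigma+Cv^{4/3}\sigma^{-1/3}p^{2/3}.
\]
\textup{(ii)} Let $Y=\sum_ig_iA_i$ be any centered $d_1\times d_2$ Gaussian matrix, with $v$ as in \eqref{eq:param}. Put $\sigma_1^2=\|\E YY^*\|$ and $\sigma_2^2=\|\E Y^*Y\|$. For $p\ge\log(2d_1+2d_2)$, with probability at least $1-e^{-p}$,
\[
\|Y\|\le\sigma_1+\sigma_2+Cv^{4/3}\min(\sigma_1,\sigma_2)^{-1/3}p^{2/3}.
\]
\end{coro}

\begin{proof}
For (i), apply Theorem~\ref{thm:edge} to $\pm W$ with $M=I/\sigma$ and $Q=I$. For (ii), apply it to the dilation $\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$, whose covariance parameter is at most $\sqrt2v$. The matrix $M=\operatorname{diag}(I/\sigma_2,I/\sigma_1)$ satisfies $S(M^2)\preceq I$ and $M^{-1}+S(M)\preceq\sigma_1+\sigma_2$.
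\end{proof}

\begin{remark}[Choosing $M$ and $Q$ in general]
Let $\Phi$ solve the Dyson equation \eqref{eq:MDE} below, and let $z>\lambda_{\rm free}$ be real. Take $M=\Phi(z)$ and $Q=I-S(\Phi'(z))\succeq I$. Differentiating \eqref{eq:MDE} gives $Q=I+S(MQM)$. After rescaling $Q$, Theorem~\ref{thm:edge} applies with leading term $z$ and with $\kappa$ equal to the condition number of $Q$. Some dependence on $M$ is unavoidable, since a supercritical spike in the GUE produces an outlier with fluctuations of order $v$.
\end{remark}

\subsection{Local laws and consequences}

For $z=E+i\eta$ with $\eta>0$, put $G(z)=(z-X)^{-1}$. The matrix Dyson equation
\begin{equation}\label{eq:MDE}
\Phi(z)^{-1}=z-A_0-S(\Phi(z))
\end{equation}
has a unique solution with $\Im\Phi(z)\prec0$ \cite{HRS}. For independent entries and $A_0=0$, it is the quadratic vector equation.

\begin{theorem}[Local law for arbitrary covariance]\label{thm:local}
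Fix $z=E+i\eta$, and suppose that $\rho\preceq-S(\Im\Phi(z))\preceq\kappa\rho$ for some $\rho>0$ and $\kappa\ge1$. Assume
\[
p\ge\log\big(2d(1+\rho/\eta)\big)\qquad\text{and}\qquad \eta\rho\ge C\kappa v^2p .
\]
Let $x,y$ be deterministic unit vectors, and write $h_x=-x^*\Im\Phi(z)x$. With probability at least $1-e^{-p}$,
\[
\|S(G-\Phi)\|\le C\kappa^{3/2}\frac{v^2p}{\eta},\qquad
|x^*(G-\Phi)y|\le C\Big(\frac{v^2p}{\eta\rho}\,h_xh_y\Big)^{1/2}.
\]
\end{theorem}

We call $X$ \emph{isotropic} if $A_0=0$ and $S(I)=I$. Then $\Phi(z)=m(z)I$, where $m(z)=\int(z-w)^{-1}\mu_{\rm sc}(dw)$ and $\mu_{\rm sc}$ is the semicircle law on $[-2,2]$. We may take $\kappa=1$ and $\rho=|\Im m(z)|$. Since $\tr S(B)=\tr B$, Theorem~\ref{thm:local} gives, with $N=v^{-2}$,
\begin{equation}\label{eq:sc}
|\tr G-m|\le\frac{Cp}{N\eta},\qquad
|x^*Gy-m\,x^*y|\le C\sqrt{\frac{p\rho}{N\eta}}
\qquad\text{when } N\eta\rho\ge Cp .
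\end{equation}
These are the optimal error terms for an $N\times N$ Wigner matrix, up to the factors of $p$.

\begin{theorem}[Edge concentration, rigidity and delocalization]\label{thm:iso}
Fix $D>0$ and a deterministic unit vector $x$. Let $X$ be isotropic, with $d\ge2$ and $N=v^{-2}\ge C_D\log d$. With probability at least $1-d^{-D}$, the following hold.

\textup{(i)} The extreme eigenvalues satisfy
\[
|\lmax(X)-2|+|\lambda_{\min}(X)+2|\le C_D\Big(\frac{\log d}{N}\Big)^{2/3}.
\]

\textup{(ii)} Put $\varepsilon=N^{-1}\log d\,\log N$. The empirical spectral measure $\mu_X$ satisfies
\[
\sup_E\big|\mu_X(-\infty,E]-\mu_{\rm sc}(-\infty,E]\big|\le C_D\,\varepsilon .
\]
If $\lambda_1\le\dots\le\lambda_d$ are the eigenvalues and $\gamma_k$ is the $k/d$ quantile of $\mu_{\rm sc}$, then
\[
|\lambda_k-\gamma_k|\le C_D\,\varepsilon\Big(\varepsilon+\frac{\min(k,d+1-k)}{d}\Big)^{-1/3}\qquad\text{for all }k .
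\]

\textup{(iii)} Every unit eigenvector $u$ of $X$ satisfies $|u^*x|^2\le C_DN^{-1}\log d$.
\end{theorem}

Take $D=4$ in (i), and control the exceptional event by Corollary~\ref{cor:super} and Cauchy--Schwarz. Since $N\le d$ (see Section~\ref{sec:prelim}), this gives
\[
\operatorname{Var}\lmax(X)\le C(\log d/N)^{4/3}.
\]
The right side is much smaller than $v^2=1/N$ once $N\gg\log^4d$.

\section{Applications}\label{sec:app}

\subsection{Arbitrary variance profiles}
Let $X$ be real symmetric with independent centered Gaussian entries. Suppose that the variances sum to one in each row and are at most $1/w$. Then $X$ is isotropic and $v^2\le2/w$. If $w\ge C\log d$, Theorem~\ref{thm:iso} and a union bound over coordinates give, with high probability,
\[
\big|\|X\|-2\big|\le C\Big(\frac{\log d}{w}\Big)^{2/3},\qquad
\max_u\|u\|_\infty^2\le\frac{C\log d}{w}.
\]
The maximum runs over all unit eigenvectors, including those at the edge. This covers Gaussian weights on any $w$-regular graph, with no assumption on its geometry.

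\subsection{Repeated entries}
The following is a symmetric version of the glued-entry model in \cite{BB}. Partition the edges of a $w$-regular graph on $d$ vertices into matchings, each with at most $r$ edges. Give all edges of the $i$th matching the same weight $g_i/\sqrt w$. The matrices $A_i$ are orthogonal in the Frobenius inner product, and $\sum_iA_i^2=I$. Hence $v^2\le2r/w$. Theorem~\ref{thm:iso} applies with $N=w/(2r)$, for every such partition, provided $r\le cw/\log d$.

\subsection{Heterogeneous samples}
Let $Y\in\mathbb R^{d_1\times d_2}$ have independent rows with laws $\mathcal N(0,\Sigma_j)$, where the $\Sigma_j$ need not commute. Corollary~\ref{cor:super}(ii) applies with
\[
\sigma_1^2=\max_j\Tr\Sigma_j,\qquad \sigma_2^2=\Big\|\sum_j\Sigma_j\Big\|,\qquad v^2=\max_j\|\Sigma_j\| .
\]
For $\Sigma_j=I$, the error is $C\min(d_1,d_2)^{-1/6}p^{2/3}$. This is the Tracy--Widom scale of the largest singular value at every aspect ratio.

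\section{The exponent $2/3$, sharpness, and limitations}\label{sec:sharp}

\subsection{Interpretation of the scale}
The following heuristic motivates the proof. Take $X$ isotropic, and set aside an independent part of it carrying a fraction $a$ of the variance. Adding this part back probes the spectrum of the rest at distance $a^2$ from the edge. At that distance the local law has error $p/(Na^2)$, which moves the edge by $p/(Na)$. The added part has covariance parameter $\sqrt{a/N}$, and contributes a further error $\sqrt{ap/N}$. Both errors are small compared with $a^2$ exactly when $a^3\gg p/N$. An edge bound at scale $a^2$ can therefore be improved repeatedly, until $a^2$ is of order $(p/N)^{2/3}$.

\subsection{Sharpness and limitations}
Let $X$ be block diagonal, with $d/N$ independent normalized GUE blocks of size $N$. Then $X$ is isotropic and $v^2=1/N$. By \cite{LR}, the top eigenvalue of one block exceeds $2+\epsilon$ with probability at least $ce^{-CN\epsilon^{3/2}}$, for $0<\epsilon\le1$. For large $N$ and $N^2\le d\le e^{cN}$, it follows that $\lmax(X)\ge2+c(\log d/N)^{2/3}$ with high probability. So Corollary~\ref{cor:super}(i) and Theorem~\ref{thm:iso}(i) are optimal up to constants. In the same example, a coordinate of an eigenvector of a block satisfies $\Prob(|u_j|^2>y)=(1-y)^{N-1}$. Hence the bound $\max_u\|u\|_\infty^2\le C\log d/N$ is also optimal.

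Our results have three limitations. For independent entries, \cite{BvH} has $\log(ed/N)$ in place of our $\log d$, which is better when $N=d^{1-o(1)}$. We do not claim that the logarithms in Theorem~\ref{thm:iso}(ii) are optimal. Finally, we treat only Gaussian matrices, and we prove the lower bound on $\lmax$ only in the isotropic case.

\section{Related literature}\label{sec:related}

\paragraph{Matrix concentration.}
Bandeira and Boedihardjo \cite{BB} showed that $v$ governs when the logarithm in the noncommutative Khintchine inequality can be removed. They expected a bound of order $\sigma+v\sqrt{\log d}$. The comparison with the free model in \cite{BBvH,BCSvH} has error $\sqrt{\sigma v}\,(\log d)^{3/4}$. For recent developments see \cite{BKNPW,CY,WLZ}. The error in Corollary~\ref{cor:super}(i) is of smaller order than $v\sqrt{\log d}$ whenever $\sigma\gg v\sqrt{\log d}$. The closest earlier result is \cite{BvH}, which proves both parts of Corollary~\ref{cor:super} for independent entries.

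\paragraph{Local laws.}
Optimal local laws and edge rigidity for correlated matrices are proved in \cite{AEK,EKS,AEKS}. These works allow non-Gaussian entries. Inside the spectrum they assume flatness, $c\tr B\preceq S(B)\preceq C\tr B$ for $B\succeq0$, which excludes sparse and band models. Erd\H{o}s, Knowles, Yau and Yin \cite{EKYY} treat independent entries with a general doubly stochastic profile. They require $w\ge d^{\delta}$ and lose a factor $d^{o(1)}$, and their bounds near the edge depend on the inverse of a stability operator. Much finer results are known for specific band geometries \cite{Sod,YY}. Our proof never inverts a stability operator.

\paragraph{Sources of the methods.}
A comparison through the random self-energy also appears in \cite{LWW}, which builds on \cite{HKR}. Random characteristics that turn the resolvent into a martingale were used for Wigner matrices by von Soosten and Warzel \cite{vSW}. Ours are matrix valued. Lemma~\ref{lem:cov} is a variant of the crossing estimates in \cite{BB,BBvH}. Appendix~\ref{app:short} interpolates between Gaussian and free noise, an idea used in \cite{CGP,BBvH,WLZ}. A regularized form of Lehner's functional also appears in Kathuria's work on matrix discrepancy \cite{Kat}.

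\section{Deterministic estimates and preliminary bounds}\label{sec:prelim}

The map $S$ preserves adjoints and the order $\preceq$, and $\Tr[B'S(B)]=\Tr[S(B')B]$. By duality, \eqref{eq:param} gives
\begin{equation}\label{eq:dual}
\sum_i|\Tr(A_iB)|^2\le v^2\|B\|_F^2\qquad\text{for all }B\in\C^{d\times d}.
\end{equation}
Taking $B=xe_k^*$ and summing over $k$ gives $\sigma^2\le dv^2$. In particular, $N\le d$ in the isotropic case. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
\|S(BTB)\|\le\|T\|\,\|S(BB^*)\|^{1/2}\|S(B^*B)\|^{1/2}.
\end{equation}
We also use the Golden--Thompson inequality $\Tr e^{H+B}\le\Tr(e^He^B)$ for Hermitian $H,B$.

\begin{lemma}[Variance of the self-energy]\label{lem:cov}
Let $B\in\C^{d\times d}$ and $T_i=S(BA_iB)$. Then
\[
\sum_iT_i^*T_i\preceq v^4\|B\|^2S(B^*B),\qquad \sum_iT_iT_i^*\preceq v^4\|B\|^2S(BB^*).
\]
\end{lemma}

\begin{proof}
Fix $x\in\C^d$ and put $B_k=\sum_jBA_jx\,e_k^*A_jB$. Then $e_k^*T_ix=\Tr(A_iB_k)$. Apply \eqref{eq:dual}, regroup the entries by the row index $l$ of $B_k$, and apply \eqref{eq:param}:
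\[
\sum_i\|T_ix\|^2\le v^2\sum_k\|B_k\|_F^2
=v^2\sum_l\Big\|\sum_j(BA_jx)_l\,A_jB\Big\|_F^2
\le v^4\|B\|^2\sum_j\|BA_jx\|^2 .
\]
The last sum equals $x^*S(B^*B)x$. For the second inequality, replace $B$ by $B^*$.
\end{proof}

The next lemma is a standard continuous-time form of the matrix Freedman inequality \cite{Tro}.

\begin{lemma}[Matrix martingales]\label{lem:mart}
Let $F_t=\sum_i\int_0^tT_i(u)\,d\beta_i(u)$, where the $\beta_i$ are independent Brownian motions and the $T_i$ are predictable $d\times d$ matrices. Suppose that $\sum_iT_i^*T_i\preceq f(u)$ and $\sum_iT_iT_i^*\preceq f(u)$ for a deterministic scalar function $f$. Then
\[
\Prob\Big(\sup_{u\le t}\|F_u\|\ge y\Big)\le2d\exp\Big(-\frac{y^2}{2\int_0^tf}\Big).
\]
\end{lemma}

\begin{proof}
Let $\widehat F$ be the Hermitian dilation of $F$. By Golden--Thompson, the second derivative of $\Tr e^H$ in a Hermitian direction $B$ is at most $\Tr(e^HB^2)$. It\^o's formula then shows that $\exp(-\frac{\theta^2}2\int_0^uf)\Tr e^{\theta\widehat F_u}$ is a positive supermartingale starting from $2d$. Apply the maximal inequality and optimize over $\theta>0$.
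\end{proof}

\section{Proof strategy and technical inputs}\label{sec:inputs}

\subsection{A local law with a random shift}
The first input compares $\Phi$ with the resolvent at a slightly shifted, matrix-valued spectral parameter. It is proved in Appendix~\ref{app:flow}.

\begin{prop}\label{prop:flow}
There is an absolute constant $c_0>0$ with the following property. Let $\Phi\in\C^{d\times d}$ be invertible and put $Z=\Phi^{-1}+S(\Phi)$. Suppose that, for some $\eta,\rho>0$ and $\kappa\ge1$,
\begin{equation}\label{eq:hyp}
\Im(\Phi^{-1})\succeq\eta+\rho,\qquad \Im Z\succeq\eta,\qquad -S(\Im\Phi)\preceq\kappa\rho .
\end{equation}
Let $p\ge\log(2d(1+\rho/\eta))$, and assume $\psi:=v^2p/(\eta\rho)\le c_0/\kappa$. Fix unit vectors $x,y$, and write $h_x=-x^*(\Im\Phi)x$.

On an extension of the probability space there is a random matrix $\Delta$ such that, with probability at least $1-e^{-p}$, the inverse $\widetilde G=(Z+\Delta-W)^{-1}$ exists and
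\begin{gather}
\|\Delta\|\le C\sqrt\kappa\,\psi\eta\le\eta/2,\qquad
\|S(\widetilde G-\Phi)\|\le C\sqrt\kappa\,\psi\rho\le\rho,\label{eq:flow1}\\
|w^*(\widetilde G-\Phi)w'|\le C\sqrt{\psi h_wh_{w'}}\le\sqrt{h_wh_{w'}}\qquad\text{for }w,w'\in\{x,y\}.\label{eq:flow2}
\end{gather}
\end{prop}

\subsection{Adding an independent Gaussian component}
The second input allows an arbitrary mean. We will apply it conditionally, to a small fraction of the noise. It is proved in Appendix~\ref{app:short}.

\begin{prop}\label{prop:short}
Let $Y$ be Hermitian and $M\succ0$, both deterministic. For $p\ge\log(2d)$, with probability at least $1-e^{-p}$,
\[
\lmax(Y+W)\le\lmax\big(Y+M^{-1}+S(M)\big)+7v\sqrt p .
\]
\end{prop}

\subsection{Proof roadmap}
Theorem~\ref{thm:edge} is proved by induction on scales. We split $W$ into a main part and a small independent part. The bound at the previous scale shows that a resolvent of the main part is positive definite. Proposition~\ref{prop:flow} computes the self-energy of this resolvent. We then use the resolvent as the test matrix in Proposition~\ref{prop:short}. Theorem~\ref{thm:local} follows from Proposition~\ref{prop:flow} by removing the shift $\Delta$, and Theorem~\ref{thm:iso} combines the first two theorems.

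\section{Proof of the edge bound: Theorem~\ref{thm:edge}}\label{sec:edge}

\subsection{Normalization}
Put $W'=Q^{-1/2}WQ^{-1/2}$ and $M'=Q^{1/2}MQ^{1/2}$, and let $S'$ be the covariance map of $W'$. The covariance parameter of $W'$ is at most $v$, and $\|M'\|\le\kappa\|M\|$. Moreover,
\[
S'(M'^2)=Q^{-1/2}S(MQM)Q^{-1/2}\preceq I,\qquad
M'^{-1}+S'(M')=Q^{-1/2}\big(M^{-1}+S(M)\big)Q^{-1/2}.
\]
So $W'\preceq M'^{-1}+S'(M')+\epsilon$ implies $W\preceq M^{-1}+S(M)+\kappa\epsilon$. We may also replace $(W',M')$ by $(\|M'\|W',M'/\|M'\|)$. It therefore suffices to prove the following statement for every centered Gaussian $W$. Define
\[
\mathcal M=\{M:\ 0\prec M\preceq I,\ S(M^2)\preceq I\},\qquad
q(\epsilon)=\sup_{M\in\mathcal M}\Prob\big(W\not\preceq M^{-1}+S(M)+\epsilon\big).
\]
Then
\begin{equation}\label{eq:goal}
q\big(C(v^2p)^{2/3}\big)\le e^{-p}\qquad\text{for all }p\ge\log(2d).
\end{equation}

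\subsection{Passing to the next scale}

\begin{lemma}\label{lem:step}
There is an absolute constant $L\ge2\cdot112^2$ such that, if $\frac1{2d}\le a\le\frac12$, $r\ge2\log(2d)$ and $a^3\ge Lv^2r$, then
\[
q(a^2/8)\le q(a^2/2)+2e^{-r}.
\]
\end{lemma}

\begin{proof}
Fix $M\in\mathcal M$, and set
\[
t=(1-a)^2,\qquad s=1-t\in[a,2a],\qquad b=a/128,\qquad J=I-(1-a)S(M^2)\succeq a .
\]
Write $W=Y+\sqrt s\,W_2$ with $Y=(1-a)W_1$, where $W_1,W_2$ are independent copies of $W$.

\medskip\noindent\textbf{Step 1. A gap from the previous scale.}
Let $M_1=(1-a)(M^{-1}-a)^{-1}$. It commutes with $M$ and satisfies $0\prec M_1\preceq M$, so $M_1\in\mathcal M$. Outside an event of probability at most $q(a^2/2)$, we have $W_1\preceq M_1^{-1}+S(M_1)+a^2/2$. Multiplying by $1-a$ gives
\[
Y\preceq M^{-1}-a+tS\big((M^{-1}-a)^{-1}\big)+a^2/2 .
\]
Since $(M^{-1}-a)^{-1}\preceq M+\frac a{1-a}M^2$, we obtain
\begin{equation}\label{eq:gap}
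M^{-1}+tS(M)-Y\succeq aJ-a^2/2 .
\end{equation}

\medskip\noindent\textbf{Step 2. The local law for $Y$.}
Let $\Phi=(M^{-1}+ib)^{-1}$. Since $0\prec M\preceq I$, functional calculus gives
\begin{equation}\label{eq:Phi}
M-b^2M^2\preceq\Re\Phi\preceq M,\qquad (b-b^3)M^2\preceq-\Im\Phi\preceq bM^2 .
\end{equation}
We apply Proposition~\ref{prop:flow} to $Y$, whose covariance map is $tS$, with
\[
\eta=sb,\qquad \rho=tb,\qquad \kappa=1,\qquad p=r .
\]
Condition \eqref{eq:hyp} holds because $\Im(\Phi^{-1})=b$ and $-tS(\Im\Phi)\preceq tb$. Also $1+\rho/\eta=1/s\le2d$, and $\psi=v^2r/(sb^2)\le128^2/L\le c_0$ for large $L$. We obtain $\Delta$ such that $(Y,\Delta)$ is independent of $W_2$ and, with probability at least $1-e^{-r}$,
\begin{equation}\label{eq:shift}
\|\Delta\|\le sb/2\le ab,\qquad \|S(\widetilde G-\Phi)\|\le b .
\end{equation}
Here $\widetilde G=(H+iP)^{-1}$, where
\[
H=M^{-1}+tS(\Re\Phi)-Y+\Re\Delta,\qquad P=b+tS(\Im\Phi)+\Im\Delta .
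\]

\medskip\noindent\textbf{Step 3. A positive test matrix.}
Assume \eqref{eq:gap} and \eqref{eq:shift}. Using \eqref{eq:Phi}, $S(M^2)\preceq I$ and $J\succeq a$, we get
\begin{align*}
H&\succeq aJ-a^2/2-b^2-ab\succeq aJ/4,\\
0\prec P&\preceq b\big(I-tS(M^2)\big)+b^3+ab\preceq bJ+3ab\preceq4bJ\preceq H .
\end{align*}
Thus $T=H^{-1/2}PH^{-1/2}$ has spectrum in $[0,1]$, and $\widetilde G=H^{-1/2}(I+iT)^{-1}H^{-1/2}$. For $w\in[0,1]$ we have $1\le(1+w)/(1+w^2)$. Therefore $H^{-1}\preceq\Re\widetilde G-\Im\widetilde G$. Applying $S$ and using \eqref{eq:Phi} and \eqref{eq:shift} gives
\[
S(H^{-1})\preceq S(\Re\Phi)-S(\Im\Phi)+2b\preceq S(M)+3b .
\]
Since $Y+H\preceq M^{-1}+tS(M)+ab$, it follows that
\begin{equation}\label{eq:cert}
Y+H+sS(H^{-1})\preceq M^{-1}+S(M)+7ab\preceq M^{-1}+S(M)+a^2/16 .
\end{equation}

\medskip\noindent\textbf{Step 4. The remaining noise.}
Condition on $(Y,\Delta)$. Apply Proposition~\ref{prop:short} to the noise $\sqrt s\,W_2$, with mean $Y-M^{-1}-S(M)$ and test matrix $H^{-1}$. By \eqref{eq:cert}, with conditional probability at least $1-e^{-r}$,
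\[
\lmax\big(W-M^{-1}-S(M)\big)\le\frac{a^2}{16}+7v\sqrt{sr}\le\frac{a^2}{16}+7a^2\sqrt{\frac2L}\le\frac{a^2}8 .
\]
Adding the three failure probabilities proves the lemma.
\end{proof}

\subsection{Iteration}
We now prove \eqref{eq:goal}. If $v^2p>1/(32L)$, it follows from Proposition~\ref{prop:short}, because then $v\sqrt p\le C(v^2p)^{2/3}$. So assume $v^2p\le1/(32L)$.

If $v\le1/(2d)$, then $\E\|W\|\le(\E\|W\|_F^2)^{1/2}\le\sqrt d\,\sigma\le dv\le1/2$. The map $g\mapsto\|W\|$ is $v$-Lipschitz. Gaussian concentration gives $\|W\|\le1/2+v\sqrt{2p}\le1$ with probability at least $1-e^{-p}$. This suffices, since $M^{-1}\succeq I$.

Now let $v>1/(2d)$. Set $a_k=2^{-k}$ and $r_k=a_k^3/(Lv^2)$, so that $r_1\ge4p$. Let $k_*$ be the largest $k$ with $r_k\ge4p$. For $1\le k\le k_*$ we have $a_k^3\ge v^2$, and hence $a_k\ge1/(2d)$. Lemma~\ref{lem:step} gives
\[
q(a_{k+1}^2/2)\le q(a_k^2/2)+2e^{-r_k},\qquad 1\le k\le k_* .
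\]
Proposition~\ref{prop:short} gives $q(a_1^2/2)=q(1/8)\le e^{-r_1}$, because $7v\sqrt{r_1}=7/\sqrt{8L}\le1/8$. Summing,
\[
q(a_{k_*}^2/8)\le3\sum_{j\ge0}e^{-4p\cdot8^j}\le e^{-p}.
\]
Finally, $r_{k_*}<32p$ gives $a_{k_*}^2\le(32Lv^2p)^{2/3}$. This proves \eqref{eq:goal} and Theorem~\ref{thm:edge}.\qed

\section{Proofs of the local law and its consequences: Theorems~\ref{thm:local} and~\ref{thm:iso}}\label{sec:local}

We use the following Ward inequalities. If $\Im(B^{-1})\succeq\eta/2$, then the identities $-\Im B=B^*\Im(B^{-1})B=B\Im(B^{-1})B^*$ give
\begin{equation}\label{eq:ward}
\|B\|\le\frac2\eta,\qquad B^*B\preceq-\frac2\eta\Im B,\qquad BB^*\preceq-\frac2\eta\Im B .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:local}}
Take $\Phi=\Phi(z)$ in Proposition~\ref{prop:flow}. By \eqref{eq:MDE}, $Z=z-A_0$ and $\Im(\Phi^{-1})=\eta-S(\Im\Phi)\succeq\eta+\rho$, so \eqref{eq:hyp} holds. Work on the event of that proposition. Since $\widetilde G^{-1}=G^{-1}+\Delta$ and $\|G\|\le1/\eta$, two applications of the resolvent identity give
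\[
G-\widetilde G=\widetilde GT\widetilde G,\qquad T=\Delta+\Delta G\Delta,\qquad \|T\|\le2\|\Delta\|\le C\sqrt\kappa\,\psi\eta .
\]
By \eqref{eq:ward} and \eqref{eq:flow1}, both $S(\widetilde G^*\widetilde G)$ and $S(\widetilde G\widetilde G^*)$ are at most $4\kappa\rho/\eta$. By \eqref{eq:ward} and \eqref{eq:flow2}, $\|\widetilde G^*x\|^2\le4h_x/\eta$ and $\|\widetilde Gy\|^2\le4h_y/\eta$. With \eqref{eq:CS}, these bounds give
\[
\|S(G-\widetilde G)\|\le C\kappa^{3/2}\psi\rho,\qquad
|x^*(G-\widetilde G)y|\le C\sqrt\kappa\,\psi\sqrt{h_xh_y}\le C\sqrt{\psi h_xh_y}.
\]
Adding \eqref{eq:flow1} and \eqref{eq:flow2} completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:iso}}
Let $p=(D+C)\log d$ and $\xi=L'p/N$, where $L'$ is a large absolute constant. By the assumption on $N$, we may take $\xi$ smaller than any prescribed absolute constant. Corollary~\ref{cor:super} gives, with probability at least $1-2e^{-p}$,
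\begin{equation}\label{eq:norm}
\|X\|\le2+C(p/N)^{2/3}\le3 .
\end{equation}

Write $\rho(z)=|\Im m(z)|\le1$. The function
\[
\eta\mapsto\eta\rho(E+i\eta)=\int\frac{\eta^2}{(E-w)^2+\eta^2}\,\mu_{\rm sc}(dw)
\]
increases continuously from $0$ to $1$. Let $\eta_E$ be the point where it equals $\xi$. For $|E|\le3$ we have $1/d\le1/N\le\eta_E\le5$. Define
\[
\mathcal D=\{E+i\eta:\ |E|\le3,\ \eta_E\le\eta\le N\}.
\]
Apply \eqref{eq:sc} on a $d^{-10}$-net of $\mathcal D$ with at most $Cd^{21}$ points. On $\mathcal D$, both $G$ and $m$ are $d^2$-Lipschitz, and $\rho\ge L'p/(N\eta)\ge L'd^{-2}$. So the estimates extend from the net to $\mathcal D$. For large $L'$, we conclude that with probability at least $1-d^{-D}$, the bound \eqref{eq:norm} holds and
\begin{equation}\label{eq:unif}
|\tr G-m|\le\frac{Cp}{N\eta}\le\frac\rho2,\qquad |\Im(x^*Gx)|\le2\rho\qquad\text{for all }z\in\mathcal D .
\end{equation}
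The rest of the argument is deterministic.

\medskip\noindent\emph{Part (iii).}
If $Xu=\lambda u$, take $z=\lambda+i\eta_\lambda$. The spectral theorem and \eqref{eq:unif} give $|u^*x|^2\le\eta_\lambda|\Im(x^*Gx)|\le2\xi$.

\medskip\noindent\emph{Part (i).}
By \eqref{eq:norm} and symmetry, it remains to bound $\lmax(X)$ from below. The formula $m(z)=(z-\sqrt{z^2-4})/2$ gives the standard estimate
\[
c\sqrt\epsilon\le\rho(2-\epsilon+i\eta)\le C\sqrt\epsilon\qquad\text{for }0<\eta\le\epsilon\le1 .
\]
Fix a small absolute constant $\gamma\in(0,1)$. Put $\epsilon=C'\xi^{2/3}$ and $E=2-\epsilon$, with $C'$ so large that $E+i\gamma\epsilon\in\mathcal D$. Suppose that $\lmax(X)<2-2\epsilon$. Then every eigenvalue is at distance at least $\epsilon$ from $E$, so
\[
|\Im\tr G(E+i\gamma\epsilon)|\le2\gamma\,|\Im\tr G(E+i\epsilon)| .
\]
By \eqref{eq:unif}, this implies $\rho(E+i\gamma\epsilon)\le6\gamma\rho(E+i\epsilon)$, which is false for small $\gamma$.

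\medskip\noindent\emph{Part (ii).}
We use Pleijel's inversion formula. For $u\ge0$,
\[
0\le\frac\pi2-\arctan u-\frac u{1+u^2}=\int_u^\infty\frac{2\,dy}{(1+y^2)^2}\le\frac\pi{1+u^2}.
\]
Let $\mu$ be a compactly supported probability measure and $m_\mu(z)=\int(z-w)^{-1}\mu(dw)$. Take $u=|E-w|/\eta$, multiply by $+1$ for $w\le E$ and by $-1$ for $w>E$, and integrate against $\mu$. This gives
\[
\Big|\pi\mu(-\infty,E]-\frac\pi2-\int_\eta^\infty\Re m_\mu(E+iy)\,dy-\eta\Re m_\mu(E+i\eta)\Big|\le\pi\eta\,|\Im m_\mu(E+i\eta)| .
\]
Apply this to $\mu_X$ and $\mu_{\rm sc}$, with $|E|\le3$ and $\eta=\eta_E$. For $y\le N$ use \eqref{eq:unif}. For $y>N$ use $|\tr G-m|\le5/y^2$, which follows from \eqref{eq:norm}. The two distribution functions differ at $E$ by at most
\[
C\xi+\frac{Cp}N\log\frac N{\eta_E}+\frac CN\le C_D\,\varepsilon .
\]
For $|E|>3$ they coincide.

Let $F$ be the semicircle distribution function. We have shown that $|F(\lambda_k)-k/d|\le C_D\varepsilon$. The derivative of $F^{-1}$ at $y\in(0,1)$ is at most $C\min(y,1-y)^{-1/3}$. Integrating it gives the stated bound on $|\lambda_k-\gamma_k|$ when $\lambda_k\in[-2,2]$. Otherwise $\min(k,d+1-k)/d\le C_D\varepsilon$, and the bound follows from \eqref{eq:norm}.\qed

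\appendix

\section{Proof of Proposition~\ref{prop:flow}}\label{app:flow}

\noindent\textbf{Step 1. The flow.}
Realize $W$ as the value at time one of $W_t=\sum_i\beta_i(t)A_i$, where the $\beta_i$ are independent Brownian motions. Put
\[
Z_t=\Phi^{-1}+tS(\Phi),\qquad \eta_t=\eta+(1-t)\rho .
\]
By \eqref{eq:hyp} and linear interpolation, $\Im Z_t\succeq\eta_t$ on $[0,1]$. Define $\Delta_t$ pathwise by the ordinary differential equation
\[
\Delta_0=0,\qquad \frac{d\Delta_t}{dt}=F_t:=S(G_t-\Phi),\qquad G_t:=(Z_t+\Delta_t-W_t)^{-1}.
\]
Let $\tau$ be the first time at which $\|\Delta_t\|=\eta/2$ or $\|F_t\|=\rho$, and set $\tau=1$ if there is none. For $t\le\tau$ we have $\Im(Z_t+\Delta_t-W_t)\succeq\eta_t/2$. So the right side of the equation is bounded and Lipschitz in $\Delta_t$, and a unique adapted solution exists up to time $\tau$.

We have $G_0=\Phi$ and $d(G_t^{-1})=S(G_t)\,dt-dW_t$. The It\^o correction for $G_t$ is $G_tS(G_t)G_t\,dt$, and it cancels the drift. Therefore
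\begin{equation}\label{eq:SDE}
dG_t=\sum_iG_tA_iG_t\,d\beta_i,\qquad dF_t=\sum_iS(G_tA_iG_t)\,d\beta_i .
\end{equation}

\medskip\noindent\textbf{Step 2. The self-energy.}
For $t\le\tau$ we have $-S(\Im G_t)\preceq2\kappa\rho$. By Lemma~\ref{lem:cov} and \eqref{eq:ward}, the stopped martingale $F_{t\wedge\tau}$ satisfies the hypothesis of Lemma~\ref{lem:mart} with
\[
f(t)=\frac{16\kappa v^4\rho}{\eta_t^3},\qquad\text{for which}\qquad \int_0^tf\le\frac{8\kappa v^4}{\eta_t^2}.
\]
Split $[0,1]$ into at most $1+\log_2(1+\rho/\eta)\le1+2p$ intervals, on each of which $\eta_t$ changes by a factor of at most two. Apply Lemma~\ref{lem:mart} at the right endpoint of each interval. With probability at least $1-e^{-p}/3$,
\begin{equation}\label{eq:F}
\eta_t\|F_t\|\le Cv^2\sqrt{\kappa p}\qquad\text{for all }t\le\tau .
\end{equation}

\medskip\noindent\textbf{Step 3. The shift.}
Integration by parts gives
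\[
K_t:=\int_0^t\eta_u\,dF_u=\eta_tF_t+\rho\Delta_t .
\]
Moreover, $\int_0^1\eta_t^2f(t)\,dt=16\kappa v^4\log(1+\rho/\eta)\le16\kappa v^4p$. By Lemma~\ref{lem:mart}, $\sup_{t\le\tau}\|K_t\|\le C\sqrt\kappa\,v^2p$ with probability at least $1-e^{-p}/3$. Together with \eqref{eq:F}, this gives
\[
\|\Delta_t\|\le C\sqrt\kappa\,\psi\eta,\qquad \|F_t\|\le C\sqrt\kappa\,\psi\rho\qquad\text{for all }t\le\tau .
\]
For small $c_0$, these bounds are strictly below the thresholds defining $\tau$. Hence $\tau=1$, and \eqref{eq:flow1} holds with $\Delta=\Delta_\tau$ and $\widetilde G=G_1$.

\medskip\noindent\textbf{Step 4. Bilinear forms.}
Put $h_w(t)=-w^*(\Im G_t)w$, so that $h_w(0)=h_w>0$. Let $\tau'$ be the minimum of $\tau$ and the first time at which $h_w(t)=2h_w$ for some $w\in\{x,y\}$. For $w,w'\in\{x,y\}$ and $t\le\tau'$, \eqref{eq:dual} and \eqref{eq:ward} give
\[
\sum_i|w^*G_tA_iG_tw'|^2\le v^2\|G_t^*w\|^2\|G_tw'\|^2\le\frac{16v^2h_wh_{w'}}{\eta_t^2}.
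\]
The integral of the right side over $[0,1]$ is at most $16v^2h_wh_{w'}/(\eta\rho)$. Apply Lemma~\ref{lem:mart} in dimension one to each of the four pairs, using \eqref{eq:SDE}. With probability at least $1-e^{-p}/3$,
\[
|w^*(G_t-\Phi)w'|\le C\sqrt{\psi h_wh_{w'}}\qquad\text{for all }t\le\tau' .
\]
For small $c_0$, the cases $w=w'$ force $\tau'=\tau$. This proves \eqref{eq:flow2}.\qed

\section{Proof of Proposition~\ref{prop:short}}\label{app:short}

Fix $\theta>0$ and put $\widetilde S(B)=S(B)+v^2B$. For $s\in(0,1]$ and Hermitian $Y$, define
\[
\Psi_s(Y)=\inf_{M\succ0}\Tr\exp\theta\big(Y+M^{-1}+s\widetilde S(M)\big)\ \ge\ \Tr e^{\theta Y}.
\]

\medskip\noindent\textbf{Step 1. Stationarity.}
The infimum is attained, because $\lmax(M^{-1}+sv^2M)\to\infty$ as $M$ leaves every compact subset of the positive definite cone. Let $M$ be a minimizer, and set
\[
K=Y+M^{-1}+s\widetilde S(M),\qquad \Gamma=e^{\theta K}\succ0,\qquad \mathcal L(B)=s\widetilde S(MBM).
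\]
The first-order condition is $\Gamma=sM\widetilde S(\Gamma)M$. It implies
\begin{equation}\label{eq:stat}
\Tr[\Gamma\mathcal L(B)]=\Tr[\Gamma B]\quad\text{for all }B,\qquad sv^2\|M\|^2\le1 .
\end{equation}
For the second claim, test $\Gamma\succeq sv^2M\Gamma M$ on a top eigenvector of $M$.

Now $\mathcal L(A_i)=sS(MA_iM)+sv^2MA_iM$. By Lemma~\ref{lem:cov} and \eqref{eq:stat},
\[
\sum_i\mathcal L(A_i)^2\preceq2s^2v^4\|M\|^2S(M^2)+2s^2v^4MS(M^2)M\preceq2v^2\big(\mathcal L(I)+\mathcal L(\mathcal L(I))\big).
\]
Pairing with $\Gamma$ and using \eqref{eq:stat} again gives
\begin{equation}\label{eq:var}
\sum_i\Tr[\Gamma\mathcal L(A_i)^2]\le4v^2\Tr\Gamma .
\end{equation}

\medskip\noindent\textbf{Step 2. One small increment.}
Fix $s_0\in(0,1)$, and let $\delta>0$ be small with $s-\delta\ge s_0$. Let $V=\sum_i\epsilon_iA_i$ with independent uniform signs $\epsilon_i$. To bound $\Psi_{s-\delta}(Y+\sqrt\delta V)$, use the test matrix $M'=(M^{-1}-\sqrt\delta V)^{-1}$. It is positive definite for small $\delta$, and the corresponding matrix in the exponent is
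\[
K'=Y+M^{-1}+(s-\delta)\widetilde S(M')
=K+\sqrt\delta\,\mathcal L(V)+\delta\big(\mathcal L(VMV)-\widetilde S(M)\big)+O(\delta^{3/2}).
\]
Since $\|M\|\le1/(v\sqrt{s_0})$ and $V$ is bounded, the required smallness of $\delta$ and the error term are uniform in $Y$ and $s$. By Golden--Thompson and $\E[VMV]=S(M)$,
\begin{align*}
\E\Psi_{s-\delta}(Y+\sqrt\delta V)&\le\Tr\big[\Gamma\,\E e^{\theta(K'-K)}\big]\\
&=\big(1+O(\delta^{3/2})\big)\Tr\Gamma+\delta\theta\Tr\big[\Gamma\big(\mathcal L(S(M))-\widetilde S(M)\big)\big]
+\frac{\delta\theta^2}2\sum_i\Tr[\Gamma\mathcal L(A_i)^2].
\end{align*}
By \eqref{eq:stat}, the middle trace equals $-v^2\Tr[\Gamma M]\le0$. With \eqref{eq:var} and $\Tr\Gamma=\Psi_s(Y)$, we conclude that
\[
\E\Psi_{s-\delta}(Y+\sqrt\delta V)\le\big(1+2\theta^2v^2\delta+O(\delta^{3/2})\big)\Psi_s(Y).
\]

\medskip\noindent\textbf{Step 3. The Gaussian limit.}
Take $\delta=(1-s_0)/k$, and iterate this inequality from $s=1$ to $s=s_0$ with $k$ independent copies of $V$. Bound $\Psi_{s_0}(\cdot)$ from below by $\Tr e^{\theta(\cdot)}$. Let $k\to\infty$, and then $s_0\to0$. The central limit theorem and Fatou's lemma give
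\[
\E\Tr e^{\theta(Y+W)}\le e^{2\theta^2v^2}\Psi_1(Y).
\]
Now let $M$ be the matrix in the statement, and put $\lambda=\lmax(Y+M^{-1}+S(M))$. The test matrix $(M^{-1}+v)^{-1}$ is at most $M$ and at most $1/v$. Hence $\Psi_1(Y)\le de^{\theta(\lambda+2v)}$. Markov's inequality with $\theta=\sqrt p/v$ yields
\[
\Prob\big(\lmax(Y+W)>\lambda+2v+4v\sqrt p\big)\le de^{-2p}\le e^{-p}.
\]
Since $p\ge\log2$, we have $2v\le3v\sqrt p$. This completes the proof.\qed

\end{document}
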